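\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\newtheorem{exam}[theo]{Example}
\newtheorem*{rema}{Remark}

\newcommand{\gro}[3]{\langle #1,#2\rangle_{#3}}
\newcommand{\B}{\mathbf B}
\newcommand{\T}{\mathcal T}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\Stab}{\operatorname{Stab}}

\title{Formal solutions in Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove analogues of the theorems of Merzlyakov and Sacerdote for periodic groups.
Once the odd exponent is large enough, a given $\forall\exists$ sentence has the same truth value in the free Burnside groups of all ranks at least two.
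Likewise, a given positive sentence that holds in one of them holds in every group of the same exponent.
Both results extend to the periodic quotients of torsion-free hyperbolic groups, and to formulas with arbitrary parameters.
\end{abstract}

\tableofcontents

\section{Introduction}

Given a group $\Gamma$, we write $\Gamma^n$ for the subgroup generated by its $n$-th powers, and say that $\Gamma$ has \emph{exponent $n$} if $\Gamma^n$ is trivial.
The free Burnside group of rank $m$ is $\B_m(n)=F_m/F_m^n$.
By a theorem of Novikov and Adian \cite{NA}, it is infinite when $m\geq 2$ and $n$ is a large odd integer.
So is $\Gamma/\Gamma^n$ if $\Gamma$ is non-elementary, torsion-free and hyperbolic \cite{Ol,DG}.
If $A$ and $B$ have exponent $n$, we denote by $A*^nB$ the largest quotient of $A*B$ of exponent $n$.
Both factors are retracts of this group, and $\B_m(n)*^n\B_k(n)=\B_{m+k}(n)$.

Coulon and Sela \cite{CS} opened the first order study of the groups $\Gamma/\Gamma^n$.
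They fix a system of equations and let $n$ grow.
Under an assumption that rules out the extraction of roots, they show that the non-abelian solutions in $\Gamma/\Gamma^n$ come from $\Gamma$.
Here we turn to formulas with alternating quantifiers.
Our guide is the periodic version of Tarski's problem.

\begin{ques}\label{que}
Let $n$ be a large odd integer.
Do the groups $\B_m(n)$, for $m\geq 2$, satisfy the same first order sentences?
More generally, is the embedding of $Q=\Gamma/\Gamma^n$ in $Q*^n\B_k(n)$ elementary?
\end{ques}

For free groups the answer is positive, by the work of Sela \cite{Se6} and of Kharlampovich and Myasnikov \cite{KM}; see \cite{Se7} for hyperbolic groups.
The first steps were Merzlyakov's theorem on positive sentences \cite{Me} and Sacerdote's theorem on $\forall\exists$ sentences \cite{Sa}.
Andr\'e and Fruchter extended these two results to acylindrically hyperbolic groups \cite{AF}.
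Coulon, Fournier-Facio and Ho built torsion-free Tarski monsters with the same positive theory as a free group \cite{CFH}.
None of these groups satisfies a law.

A law changes the problem in two ways.
First, the abelianization of $\B_m(n)$ is finite, of order $n^m$, so any first order definition of the derived subgroup would reveal the rank.
Second, one cannot simply transfer sentences from the free group, as is done for random groups \cite{KS}.

\begin{exam}[Roots]\label{exa}
The sentence $\forall x\,\exists y\ (y^2=x)$ fails in free groups and holds in every group of odd exponent.
The sentence $\forall x\,\exists y\ (y^3=x)$ holds in $\B_m(n)$ if and only if $n$ is prime to $3$.
\end{exam}

Our first result is a periodic form of Sacerdote's theorem.
It makes no assumption on roots or on the prime divisors of $n$.
The letters $z,u,x,y$ below stand for tuples of variables.

\begin{theo}[see Section~\ref{sec:AE}]\label{thm:AE}
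Let $\Gamma$ be a non-elementary, torsion-free, hyperbolic group and let $\ell\in\mathbb N$.
There is $N$ such that for every odd $n\geq N$ the group $Q=\Gamma/\Gamma^n$ has the following property.
Consider a formula
\[
\varphi(z)=\exists u\,\forall x\,\exists y\ \theta(z,u,x,y),
\]
where $\theta$ is quantifier free and contains at most $\ell$ occurrences of the variables $y$.
If a tuple $a$ satisfies $\varphi$ in $Q$, then it satisfies $\varphi$ in $Q*^nB$, for every free Burnside group $B$ of exponent $n$.
\end{theo}

A $\forall\exists$ sentence and its negation are both of this form.
Taking $\Gamma=F_2$ gives the next statement.

\begin{coro}
For every $\forall\exists$ sentence there is $N$ such that, for every odd $n\geq N$, the sentence holds either in all the groups $\B_m(n)$ with $2\leq m\leq\infty$, or in none of them.
\end{coro}

\begin{rema}
The bound $N$ does not depend on the parameters, on the rank of $B$, or on the length of the subwords of $\theta$ that avoid $y$.
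It does depend on $\ell$, so our results are asymptotic in the exponent, like those of \cite{CS}.
We have not been able to remove this dependence, nor to treat all first order formulas.
For any single exponent Question~\ref{que} remains open, even for the set of all $\forall\exists$ sentences.
\end{rema}

\paragraph{Positive theory.}
A formula is \emph{positive} if it contains no negation.
Merzlyakov showed that if a positive sentence holds in a non-abelian free group, then each existential variable can be taken to be a word in the universal variables that precede it.
Such words are called a \emph{formal solution}.
The same is true in periodic quotients, with words that may depend on $n$, as in Example~\ref{exa}.
We write $E_k=Q*^n\B_k(n)$, and $t_1,\dots,t_k$ for the free generators of the second factor.
Thus $Q=E_0\subset E_1\subset E_2\subset\cdots$.

\begin{theo}[see Section~\ref{sec:pos}]\label{thm:pos}
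Let $\Gamma$ be a non-elementary, torsion-free, hyperbolic group.
Consider a formula
\[
\varphi(z)=\forall x_1\exists y_1\cdots\forall x_k\exists y_k\ \theta(z,x_1,y_1,\dots,x_k,y_k),
\]
where $\theta$ is positive and quantifier free.
There is $N$ such that the following holds for every odd $n\geq N$.
If a tuple $a$ satisfies $\varphi$ in $Q=\Gamma/\Gamma^n$, then there are elements $w_i\in E_i$ such that $\theta(a,t_1,w_1,\dots,t_k,w_k)$ holds in $E_k$.

In particular, if $\varphi$ is a sentence, then it holds in $Q$ if and only if it holds in every group of exponent $n$.
\end{theo}

For instance, the statement that every product of $g+1$ commutators is a product of $g$ commutators is a positive sentence.
It fails in the free nilpotent group of class two, rank $2g+2$ and exponent $p$, for any odd prime $p$.
Hence the commutator width of $\Gamma/\Gamma^n$ exceeds any given bound once the odd integer $n$ is large enough.

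\paragraph{Retractions with partial sections.}
Theorem~\ref{thm:AE} follows from an algebraic statement.
It provides retractions $E_k\to Q$ through which any bounded portion of the multiplication table of $Q$ can be lifted.
The order of the quantifiers matters: the retraction is chosen before the portion to be lifted.

\begin{theo}[see Section~\ref{sec:sections}]\label{thm:sections}
Let $\Gamma$ be a non-elementary, torsion-free, hyperbolic group and let $T\in\mathbb N$.
There is $N$ such that the following holds for every odd $n\geq N$, with $Q=\Gamma/\Gamma^n$.
For every $k$ and every finite subset $W\subset E_k$, there is a retraction $f\colon E_k\to Q$ with the following property.
Given any $T$ pairs $(g_i,g_i')$ of elements of $Q$, there is a map $s\colon Q\to E_k$ such that
\begin{enumerate}
\item $f\circ s$ is the identity of $Q$;
\item $s(f(w))=w$ for every $w\in W$;
\item $s(g_ig_i')=s(g_i)s(g_i')$ for every $i$.
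\end{enumerate}
\end{theo}

\paragraph{Strategy.}
The group $Q$ is the direct limit of groups $\Gamma_j$ acting on uniformly hyperbolic spaces $X_j$ with cone points.
Finitely many relations in $Q$ give finitely many triangles in some $X_j$, where we have no control on $j$.
We move these triangles down to $X_{j-1}$, then to $X_{j-2}$, and so on.
A triangle that surrounds a cone point does not lift.
Breaking it into pieces at each step would make the number of triangles unbounded.

We avoid this as follows.
We cut the sides at the cone points that come within a distance $r$ of them.
For a suitable $r$, each triangle becomes a tripod with at most one smaller triangle at its center, and this smaller triangle lifts.
A cone point does not lift to a point of $X_{j-1}$, so we replace it by an endpoint of the axis that was coned off.
The number of triangles then never increases.

In the other direction we carry \emph{connections}, which generalize maps $\Gamma_j\to E$ that are multiplicative on given triangles.
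A connection passes from $\Gamma_{j-1}$ to $\Gamma_j$ because $E$ has exponent $n$.
The free generators $t_i$ are inserted along \emph{markers}, that is, elements whose geodesics cross more cone points than the central triangles can account for.
We use neither limit groups nor the shortening argument.

Several of these ideas have ancestors.
Choosing a threshold that suits finitely many triangles comes from the canonical representatives of Rips and Sela \cite{RS}.
Counting triangles after cutting is the principle behind Delzant's invariant \cite{De}, and sending vertices to infinity to preserve this count is a device of Delzant and Potyagailo \cite{DP}.
Markers play the role of Merzlyakov's words.
The survival of aperiodic words in periodic quotients goes back to \cite{NA}; see \cite{Co13} for a geometric treatment.

\paragraph{Outline of the article.}
Section~\ref{sec:prelim} collects what we need about hyperbolic spaces and about the approximations of $Q$.
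In Section~\ref{sec:cut} we cut and lift triangles.
Markers are built in Section~\ref{sec:markers}.
Section~\ref{sec:conn} introduces connections and proves the induction step.
The three theorems are deduced in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic geometry}

We refer to \cite{CDP,GH} for background.
All our spaces are $\delta$-hyperbolic length spaces, where $\delta$ is the absolute constant of Theorem~\ref{thm:approx}.
We write $|x-y|$ for the distance, $\gro xyz$ for the Gromov product, and $\|g\|=\inf_z|gz-z|$ for the translation length.
The symbol $O(1)$ denotes a quantity bounded by an absolute constant.
In particular, the bound depends neither on the group nor on the exponent.

\paragraph{Geodesics.}
For $x,y\in X\cup\partial X$, we write $[x,y]$ for a $(1,O(1))$-quasi-geodesic from $x$ to $y$, and call it a geodesic.
The geodesics joining a bounded number of points form a tree, up to an additive error $O(1)$.
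Metric statements about such configurations are to be checked in that tree.
For instance, $\gro xyc=d(c,[x,y])+O(1)$.
Similarly, the \emph{overlap}
\[
\ov(x,y;x',y')=\tfrac12\,\big|\,|x-x'|+|y-y'|-|x-y'|-|y-x'|\,\big|
\]
is the length of the common part of $[x,y]$ and $[x',y']$, up to $O(1)$.
It is at most $|x-y|$.

We also use the stability of local quasi-geodesics.
A path that is a uniform quasi-geodesic at a large enough scale is a uniform quasi-geodesic.
It lies at Hausdorff distance $O(1)$ from the geodesic joining its endpoints.

\paragraph{Visual distances.}
Fix $\lambda>0$, small in terms of $\delta$.
For $c\in X$ and $x,y\in X\cup\partial X$, define $D_c(x,y)$ by
\[
e^{-\lambda D_c(x,y)}=\inf\sum_{i=1}^ke^{-\lambda\gro{x_{i-1}}{x_i}c},
\]
where the infimum is over all sequences $x=x_0,\dots,x_k=y$ with $k\geq1$.
This function is symmetric in $x,y$ and invariant under isometries.
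By construction,
\begin{equation}\label{eq:visual}
e^{-\lambda D_c(x,z)}\leq e^{-\lambda D_c(x,y)}+e^{-\lambda D_c(y,z)}.
\end{equation}
Moreover $D_c(x,y)=\gro xyc+O(1)$.
This is the usual construction of a visual metric \cite[Chapitre~7]{GH}.
Its proof uses only the four point inequality, so it applies to $X\cup\partial X$.

\subsection{Approximation of periodic groups}

We use the construction of Delzant and Gromov \cite{DG}, as developed in \cite{Co14} and in Appendix~A of \cite{CS}.

\begin{theo}[{\cite[Appendix A]{CS}}]\label{thm:approx}
There are $\delta>0$ and positive functions $\rho=\rho(n)$ and $\epsilon=\epsilon(n)$, with $\rho\to\infty$ and $\epsilon\rho\to0$ as $n\to\infty$, such that the following holds.
Let $\Lambda$ be a torsion-free hyperbolic group.
For every odd $n$ that is large in terms of $\Lambda$, and every finitely generated non-cyclic subgroup $\Gamma$ of $\Lambda$, there are groups $\Gamma_j$ acting by isometries on spaces $X_j$ and $\dot X_j$, with the properties below.
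\begin{itemize}
\item[(A1)]
The spaces $X_j$ and $\dot X_j$ are $\delta$-hyperbolic length spaces, and the action on $X_j$ is non-elementary.

\item[(A2)]
For the action on $X_j$, every element of $\Gamma_j$ is either loxodromic, or elliptic of order dividing $n$.
A loxodromic element lies in a unique maximal elementary subgroup.
This subgroup is infinite cyclic, and its generators are called \emph{primitive}.
Two loxodromic elements with a common fixed point at infinity lie in the same such subgroup.

\item[(A3)]
Let $R_j$ be the set of primitive elements $u$ with $\|u\|\leq10\delta$, and $K_j$ the subgroup generated by their $n$-th powers.
Then $\Gamma_0=\Gamma$ and $\Gamma_{j+1}=\Gamma_j/K_j$.
The direct limit of these groups is $Q=\Gamma/\Gamma^n$, and it is infinite.

\item[(A4)]
The space $\dot X_j$ is obtained from the rescaled space $\epsilon X_j$ by attaching one cone of radius $\rho$ for each subgroup $\langle u\rangle$ with $u\in R_j$.
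Its metric is the largest one for which the inclusions of $\epsilon X_j$ and of the cones are $1$-Lipschitz.
The base of the cone lies within $O(1)$ of the axis of $u$ in $\epsilon X_j$, and the stabilizer of its apex is $\langle u\rangle$.

There is a concave non-decreasing function $\mu$, with $\mu(0)=0$ and with $d\leq\pi\sinh(\mu(d)/2)$ whenever $\mu(d)<2\rho$, such that two points at distance $d$ in $\epsilon X_j$ are at distance between $\mu(d)$ and $d$ in $\dot X_j$.

\item[(A5)]
We have $X_{j+1}=\dot X_j/K_j$.
The images of the apices of $\dot X_j$ are the \emph{apices} of $X_{j+1}$.
In both spaces, the apices are at distance at least $2\rho$ from one another, and at least $\rho$ from the image of $\epsilon X_j$.
If $z\in\epsilon X_j$, then the ball $B(z,\rho/20)$ of $\dot X_j$ maps isometrically onto the corresponding ball of $X_{j+1}$, and each non-trivial element of $K_j$ moves $z$ by at least $\rho/5$.

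\item[(A6)]
Let $Z\subset X_{j+1}$ satisfy $\gro z{z'}c>13\delta$ for all $z,z'\in Z$ and every apex $c$.
Any preimage of a point of $Z$ lies in a unique subset $\tilde Z\subset\dot X_j$ that maps isometrically onto $Z$.
If $g\in\Gamma_{j+1}$ and $gZ$ meets $Z$, then $g$ has a unique preimage $\tilde g\in\Gamma_j$ such that $\tilde g\tilde z=\tilde z'$ whenever $\tilde z,\tilde z'\in\tilde Z$ lie over points with $gz=z'$.

\item[(A7)]
The stabilizer of an apex of $X_j$ is cyclic of order $n$.
Let $g\in\Gamma_j$ be non-trivial and elliptic.
It fixes at most one apex.
If it fixes an apex $c$, then it has a power $v$ such that, for every $z$,
\[
|gz-z|\geq2|z-c|-2\rho-O(1)\quad\text{and}\quad|vz-z|\geq2|z-c|-O(1).
\]
If it fixes no apex, then there is a point $p$ such that $|gz-z|\geq2|z-p|-O(1)$ for every $z$.
\end{itemize}
\end{theo}

In \cite{CS}, the cone-off is described in Section~A.1.1, and properties (A5) and (A6) in Sections~A.1.2 and~A.1.3.
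Property (A7) comes from Sections~A.1.4 and~A.2.3, and the sequence itself is built in Section~A.2.
The last assertion of (A2) follows from the finiteness of the acylindricity parameter.
The critical exponent given there depends only on the constant $\tau$ of what is called a $\tau$-bootstrap.
The action of $\Lambda$ on its Cayley graph is a $\tau$-bootstrap, and this property passes to non-elementary subgroups with the same $\tau$.
This gives the uniformity in $\Gamma$.

\paragraph{Conventions.}
We fix $\Lambda$, $\Gamma$ and $n$ as in the theorem.
We assume that $n$ is so large that $\rho$ and $1/(\epsilon\rho)$ exceed all the absolute constants that we meet.
We fix a point $o\in X_0$ and also write $o$ for its images in the other spaces.
When the level is clear, we use the same letter for an element of $\Gamma_j$ and for its images in the later groups and in $Q$.
The map $X_j\to X_{j+1}$ is $\epsilon$-Lipschitz.
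Hence a given element moves $o$ by at most $1$ at all large levels.

\section{Cutting and lifting triangles}\label{sec:cut}

Let $V_j$ be the disjoint union of $\Gamma_j$ and of the set of its primitive elements.
We call the former \emph{group vertices} and the latter \emph{ideal vertices}.
The group $\Gamma_j$ acts on them by left multiplication and by conjugation respectively.

In metric statements, a group vertex $g$ stands for the point $go$, and an ideal vertex $s$ for its attracting point $s^+\in\partial X_j$.
By (A2), distinct ideal vertices give distinct points at infinity, and the stabilizer of $s$ is $\langle s\rangle$.
Every vertex is at distance at least $\rho$ from the apices.
A \emph{triangle} is a set of three distinct vertices.

In this section we fix $j$.
Unless stated otherwise, vertices belong to $V_{j+1}$ and apices to $X_{j+1}$.

\subsection{The cutting radius}

Let $r\in[\rho/10,\rho/5]$.
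An apex $c$ \emph{cuts} a pair $(x,y)$ of distinct vertices if $D_c(x,y)<r$.
In that case it is within $r+O(1)$ of $[x,y]$.
Otherwise it is at distance at least $r-O(1)$ from $[x,y]$.
Since the apices are $2\rho$-separated, we have the following fact.
\begin{itemize}
\item[$(*)$] Two apices within $\rho/5+O(1)$ of a geodesic project onto it at least $3\rho/2$ apart.
\end{itemize}
An apex is \emph{bad} for a triangle if it cuts exactly one of its sides.

\begin{lemm}\label{lem:radius}
There is an absolute constant $C$ with the following property.
For every finite set $\T$ of triangles, there is $r\in[\rho/10,\rho/5]$ such that
\begin{enumerate}
\item every triangle, in $\T$ or not, has finitely many bad apices;
\item the numbers of bad apices of the triangles of $\T$ add up to at most $C|\T|/\rho$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $b(r)$ be the number of bad apices of a given triangle.
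There are countably many triangles, so it suffices to prove that
\[
\int_{\rho/10}^{\rho/5}b(r)\,dr=O(1).
\]
For an apex $c$, let $m_1\leq m_2\leq m_3$ be the values of $D_c$ on the three sides.
Then $c$ is bad exactly when $m_1<r\leq m_2$.
By \eqref{eq:visual},
\[
\lambda(m_2-m_1)\leq\ln\left(1+e^{-\lambda(m_3-m_2)}\right)\leq e^{-\lambda(m_3-m_2)}\leq1 .
\]
Only the apices with $m_1\leq\rho/5$ contribute to the integral.
For these, $m_2\leq\rho/5+O(1)$, and $m_3$ is the distance from $c$ to the center of the triangle, up to $O(1)$.
By $(*)$, for each integer $i\geq0$ only $O(1)$ of them satisfy $i\rho\leq m_3<(i+1)\rho$.
The integral is therefore at most
\[
O(1)\Big(1+\sum_{i\geq1}e^{-\lambda(i\rho-\rho/5)}\Big)=O(1).\qedhere
\]
\end{proof}

For the rest of this section, $r$ satisfies the first conclusion of the lemma.

\subsection{Chains and loops}\label{sec:loops}

\paragraph{Chains.}
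We order the apices that cut $(x,y)$ by their projections on $[x,y]$.
By $(*)$, $c$ precedes $c'$ if and only if $\gro x{c'}c<\rho$.
This condition does not involve $y$.

Suppose that these apices accumulate at $x$, which is then an ideal vertex.
Let $z$ be a third vertex.
An apex that cuts $(x,y)$ or $(x,z)$ far enough toward $x$ does not cut $(y,z)$.
Only finitely many apices are bad for $\{x,y,z\}$, so the sequences of apices cutting $(x,y)$ and $(x,z)$ agree near $x$.
Hence accumulation at $x$ does not depend on $y$.
When it occurs we say that $x$ is \emph{buried}.

The \emph{chain} of $(x,y)$ is the sequence formed by $x$, the cutting apices in their order, and $y$, where a buried endpoint is omitted.
A \emph{segment} is a pair of consecutive terms of some chain.
These notions are $\Gamma_{j+1}$-equivariant, and exchanging $x$ and $y$ reverses the chain.

\paragraph{Loops.}
Let $\{x,y,z\}$ be a triangle.
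An apex is \emph{central} if it cuts all three sides.
It has \emph{type $x$} if it cuts $(x,y)$ and $(x,z)$ but not $(y,z)$.
Types $y$ and $z$ are defined in the same way.

Suppose that $c$ precedes $c'$ in the chain of $(x,y)$.
By $(*)$, either $c$ projects at least $3\rho/4$ before the center of the triangle, or $c'$ projects at least $3\rho/4$ after it.
In the first case $c$ does not cut $(y,z)$, and in the second case $c'$ does not cut $(x,z)$.
It follows that there is at most one central apex.
Moreover, in the chain of $(x,y)$, the apices of type $x$ come first, then the central apex if there is one, and then those of type $y$.
The bad apices may occur anywhere.

Let $A_x$ be the sequence formed by $x$ (unless it is buried), the apices of type $x$, and the central apex if there is one.
It is a subsequence of both chains issued from $x$.
It has a last term $x'$, because its terms do not project further than $3\rho/4$ beyond the center.
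Two consecutive terms of $A_x$ are joined by a piece of each of the two chains, and these two pieces form a \emph{loop}.
We do the same at $y$ and at $z$.
If there is a central apex, then $x'=y'=z'$.
Otherwise, the remaining pieces of the three chains form the \emph{central loop}, through $x'$, $y'$ and $z'$.

All the other terms of the loops are bad apices, and each bad apex lies in exactly one loop.
A loop with only two terms is a segment traversed back and forth.
We call the other loops \emph{essential}.
If the triangle has $b$ bad apices and its essential loops have $l_1,l_2,\dots$ terms, then
\begin{equation}\label{eq:count}
\sum_i(l_i-2)\leq1+b\quad\text{and hence}\quad\sum_il_i\leq3(1+b).
\end{equation}

\begin{defi}
Let $S$ be a finite set of vertices and apices, with at least two elements.
We say that $S$ is \emph{clear} if $\gro vwc\geq\rho/20$ for every apex $c$ and all $v,w\in S\setminus\{c\}$.
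\end{defi}

\begin{lemm}\label{lem:clear}
Every segment is clear. So is the set of terms of every loop.
\end{lemm}

\begin{proof}
Fix an apex $c$, and write $v\approx w$ if $\gro vwc\geq r-O(1)$.
By the four point inequality, we may treat this relation as transitive a bounded number of times.
It implies $\gro vwc\geq\rho/20$.

If $c$ does not cut $(x,y)$, then $x\approx y$.
Let $v\neq c$ be a term of the chain of $(x,y)$.
We claim that $v\approx x$ if $c$ does not cut $(x,y)$, or if $v$ precedes $c$.
We may assume that $v$ is an apex, with projection $\hat v$ on $[x,y]$.
Up to $O(1)$, the geodesic $[x,v]$ lies in $[x,\hat v]\cup B(v,r)$.
The apex $c$ is at distance at least $2\rho-r$ from this ball.
It is at distance at least $r-O(1)$ from $[x,\hat v]$, by assumption in the first case and by $(*)$ in the second.
This proves the claim.

The terms of a segment, other than $c$, are therefore all related to the same endpoint of the chain.
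So segments are clear.
For a loop of the triangle $\{x,y,z\}$ there are three cases, up to symmetry.
\begin{itemize}
\item
If $c$ cuts at most one side, then $x\approx y\approx z$.
Every term of the three chains, other than $c$, is related to one of these vertices.
\item
If $c$ has type $x$, then $y\approx z$.
The terms that precede $c$ in the two chains issued from $x$ are related to $x$.
All the other terms, except $c$, are related to $y$.
No loop contains terms of both kinds.
\item
If $c$ is central, then the terms of a loop, other than $c$, all precede $c$ in the two chains issued from one vertex.
They are related to that vertex.\qedhere
\end{itemize}
\end{proof}

\subsection{Lifting clear sets}\label{sec:lift}

Fix a large absolute constant $\kappa$.
The \emph{hull} $Z(S)$ of a clear set $S$ consists of the points $z\in X_{j+1}$ that are at distance at least $\rho/40$ from all the apices and satisfy $\gro vwz\leq\kappa$ for some $v,w\in S$.

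Let $c$ be an apex and $z\in Z(S)$, with $v,w$ as above.
We may assume that $v\neq c$.
Then $\gro zvc\geq\rho/40-O(1)$.
Indeed, this product is at least $\gro vwc-O(1)$ if $w\neq c$, and at least $|z-c|-O(1)$ if $w=c$.
Since $S$ is clear, we get $\gro z{z'}c\geq\rho/40-O(1)$ for all $z,z'\in Z(S)$.
Hence (A6) applies: the hull has an isometric lift $\tilde Z\subset\dot X_j$, unique up to the action of $K_j$.

The choice of $\tilde Z$ determines a \emph{lift} of each element of $S$, as follows.
\begin{itemize}
\item
Let $g\in S$ be a group vertex.
Then $go\in Z(S)$.
The point of $\tilde Z$ above it is $\tilde go$ for a unique preimage $\tilde g$ of $g$.
This group vertex of $V_j$ is the lift of $g$.

\item
Let $c\in S$ be an apex.
The hull meets $B(c,\rho/2)$, along a geodesic from $c$ to another element of $S$.
Each point of $\tilde Z$ above this ball is at distance less than $\rho/2$ from an apex above $c$.
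Two such points are at distance less than $\rho$ from each other.
So they give the same apex of $\dot X_j$, which is the lift of $c$.

\item
Let $s\in S$ be an ideal vertex, and $z$ a point of its axis.
For all large $k$, the point $s^kz$ is within $O(1)$ of the geodesic from $s^+$ to another element of $S$, and it belongs to $Z(S)$.
The lift of $s$ is the preimage $\tilde s$ provided by (A6).
It is loxodromic and primitive, because its image $s$ is.
We regard it as an ideal vertex of $V_j$.
\end{itemize}
We call the resulting family a \emph{lift of $S$}.
The construction is $\Gamma_j$-equivariant, and the lifts of $S$ form one $K_j$-orbit.
A lift of $S$ restricts to a lift of any subset with at least two elements.

\begin{lemm}\label{lem:lifts}
Let $v$ belong to some clear set.
The lifts of $v$ obtained from all the clear sets containing it form a single $K_j$-orbit.
The stabilizer in $K_j$ of such a lift is trivial if $v$ is a vertex.
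If $v$ is an apex, it is $\langle u^n\rangle$, where $\langle u\rangle$ is the stabilizer of the lift in $\Gamma_j$.
\end{lemm}

\begin{proof}
For group vertices and apices, the lifts are all the preimages of $v$, and the stabilizers are given by (A4) and (A7).

Let $s$ be an ideal vertex that belongs to two clear sets.
Both hulls contain a common set $O=\{s^kz : k\geq k_0\}$.
We translate one of the lifted hulls by an element of $K_j$, so that the two lifts of $s^{k_0}z$ coincide.
By uniqueness in (A6), the two lifts of $O$ coincide, and so do the two lifts of $s$.
Finally, $\langle\tilde s\rangle\cap K_j$ is trivial, since $s$ has infinite order.
\end{proof}

\section{Aperiodic elements and markers}\label{sec:markers}

\subsection{Aperiodic elements}

\begin{defi}
An element $g\in\Gamma_j$ is \emph{aperiodic} if, in $X_j$,
\[
\ov(o,go;\gamma o,\gamma go)\leq10\rho\quad\text{for every }\gamma\in\Gamma_j\setminus\{1\}.
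\]
\end{defi}

Every element with $|go-o|\leq10\rho$ is aperiodic.
The next lemma shows that, however long it is, an aperiodic element is never cut at a later level.

\begin{lemm}\label{lem:aper}
Let $g\in\Gamma_j$ be non-trivial and aperiodic, with image $\bar g\in\Gamma_{j+1}$.
\begin{enumerate}
\item We have $\gro o{\bar go}c\geq\rho-O(1)$ for every apex $c$ of $X_{j+1}$.
\item The element $\bar g$ is non-trivial, and $(1,g)$ is a lift of the clear pair $(1,\bar g)$.
\item The element $\bar g$ is aperiodic.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\sigma$ be the geodesic $[o,go]$ of $X_j$, parametrized by arc length in $\epsilon X_j$.
The function $\phi(z)=\gro z{go}o$, computed in $\epsilon X_j$, is $1$-Lipschitz and satisfies $\phi(\sigma(t))=t+O(1)$.

Let $u\in R_j$.
If $\sigma$ follows the axis of $u$ along a length $L$ in $X_j$, then $\sigma$ and $u\sigma$ overlap along a length $L-O(1)$.
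Hence $L\leq10\rho+O(1)$.
Since $\epsilon\rho$ is small, the oscillation of $\phi$ on the base of any cone is bounded by an absolute constant $\Delta\geq1$.

For two points $z,z'$ of such a base, at distance $d$ in $\epsilon X_j$, the concavity of $\mu$ gives
\[
|\phi(z)-\phi(z')|\leq\min\{d,\Delta\}\leq\frac{\Delta}{\mu(\Delta)}\,\mu(d).
\]
Their distance in the cone is at least $\mu(d)$, so $\phi$ has an $O(1)$-Lipschitz extension to each cone.
By the definition of the metric of $\dot X_j$, the extended function is $O(1)$-Lipschitz on $\dot X_j$.
Therefore $\sigma$ is an $(O(1),O(1))$-quasi-geodesic of $\dot X_j$.

By (A5), its image $\bar\sigma$ in $X_{j+1}$ is such a quasi-geodesic at scale $\rho/20$.
It is thus a uniform quasi-geodesic, at Hausdorff distance $O(1)$ from $[o,\bar go]$.
It stays at distance at least $\rho$ from the apices, which proves the first assertion.

Apply (A6) to the union of $\bar\sigma$ and of the $O(1)$-neighborhood of $[o,\bar go]$, and take the isometric lift through $o$.
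By uniqueness of path lifting, the part above $\bar\sigma$ is $\sigma$.
So the point above $\bar go$ is $go$.
If $\bar g$ were trivial, then $g$ would be a non-trivial element of $K_j$ fixing $o$, contrary to (A5).
This proves the second assertion.

Suppose that $\bar\sigma$ and $\bar\gamma\bar\sigma$ overlap by more than $10\rho$, for some $\bar\gamma\in\Gamma_{j+1}$.
Let $D$ be a large absolute constant.
There are points $p,q$ on $\bar\sigma$ and $p',q'$ on $\bar\gamma\bar\sigma$ such that $|p-q|=D$, while $|p-p'|$ and $|q-q'|$ are $O(1)$, independently of $D$.
The subpaths from $p$ to $q$ and from $p'$ to $q'$ lie in $B(p,\rho/20)$.

We lift this ball isometrically, so that the first subpath lifts into $\sigma$.
The second one then lifts into $\gamma\sigma$, for some preimage $\gamma$ of $\bar\gamma$.
By (A4), the lifted points satisfy, in $\epsilon X_j$,
\[
|p-q|\geq D,\qquad|p-p'|=O(1),\qquad|q-q'|=O(1).
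\]
So $\sigma$ and $\gamma\sigma$ overlap in $X_j$ by at least $(D-O(1))/\epsilon>10\rho$.
Since $g$ is aperiodic, $\gamma=1$, and hence $\bar\gamma=1$.
\end{proof}

\subsection{Markers}

We first find apices close to the base point.

\begin{lemm}\label{lem:apex}
For infinitely many $j$, the space $X_j$ has an apex $c$ with $|o-c|\leq\rho+O(1)$.
\end{lemm}

\begin{proof}
By (A7), it suffices to find, at arbitrarily large levels, a non-trivial element that fixes an apex and moves $o$ by at most $1$.

Fix $b\in\Gamma$ with non-trivial image in $Q$.
Take $j$ so large that $b$ has finite order in $\Gamma_j$, and that all its powers and all the generators of $\Gamma$ move $o$ by at most $1$.
By (A7), $b$ fixes no apex, and the corresponding point $p$ is within $O(1)$ of $o$.
Hence $\gro z{bz}o=O(1)$ for every $z$.

Let $D$ be a large absolute constant.
The orbit of $o$ is unbounded, so some $g\in\Gamma_j$ satisfies $D\leq|go-o|\leq D+1$.
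By the four point inequality, one of the products $\gro{g^{-1}o}{go}o$ and $\gro{g^{-1}o}{bgo}o$ is $O(1)$.
Thus $\gro{\gamma^{-1}o}{\gamma o}o=O(1)$, for $\gamma=g$ or for $\gamma=bg$.
As $D$ is large, this element $\gamma$ is loxodromic.
It moves $o$ by at most $D+2$.
Its images in $\Gamma_{j+1}$ and $\Gamma_{j+2}$ move $o$ by at most $\epsilon(D+2)$, and they are non-trivial by (A5).

Suppose that the image $\bar\gamma\in\Gamma_{j+1}$ is loxodromic.
It is a power of a primitive element $u$, whose stable translation length is at most $\epsilon(D+2)$.
Then $\|u\|\leq\epsilon(D+2)+8\delta\leq10\delta$.
So $u\in R_{j+1}$, and the image of $\gamma$ in $\Gamma_{j+2}$ fixes an apex.

Suppose now that $\bar\gamma$ is elliptic.
We claim that it fixes an apex.
Otherwise, consider the point $p$ given by (A7).
The finite group $\langle\bar\gamma\rangle$ has an orbit of diameter $O(1)$.
Both this orbit and $o$ are within $O(1)$ of $p$, so $\langle\bar\gamma\rangle o$ has diameter $O(1)$.
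By (A6), this finite set has an isometric lift through $o$, which is preserved by a preimage of $\bar\gamma$.
That preimage moves $o$ by at most $\epsilon(D+2)$, so it equals $\gamma$ by (A5).
Thus $\gamma$ has a finite orbit, which is impossible for a loxodromic element.
\end{proof}

An unordered pair of distinct apices has trivial stabilizer.
Indeed, the square of an element preserving the pair is trivial by (A7), and $\Gamma_j$ has no involution by (A2).

\begin{defi}
An element $x\in\Gamma_j$ is a \emph{marker of size $M$} if it is aperiodic, if $|xo-o|\leq3\rho(M+1)$, and if there are apices $c_0,\dots,c_M$ such that
\begin{enumerate}
\item the pairs $\{c_{i-1},c_i\}$ lie in $M$ distinct $\Gamma_j$-orbits;
\item for every $r\in[\rho/10,\rho/5]$, the apices that cut $(1,x)$ are $c_0,\dots,c_M$, in this order.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:marker}
For every $M\geq1$, there are infinitely many $j$ such that $\Gamma_j$ contains a marker of size $M$.
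\end{prop}

\begin{proof}
Since $Q$ is infinite, there is a subset $U\subset\Gamma$ with $2n^2(M+1)$ elements that injects in $Q$.
Take a level $j$ and an apex $c$ as in Lemma~\ref{lem:apex}, such that all the elements of $U$ move $o$ by at most $1$.

The pairs $\{c,bc\}$ and $\{c,b'c\}$ are in the same orbit if and only if $b'$ belongs to $\Stab(c)\{b,b^{-1}\}\Stab(c)$.
This set has at most $2n^2$ elements.
So we can choose $b_1,\dots,b_M\in U$, none of which fixes $c$, such that the pairs $\{c,b_ic\}$ lie in distinct orbits.

By (A7), there is $v\in\Stab(c)$ with $\gro o{vo}c=O(1)$.
Put
\[
g_i=vb_1vb_2\cdots vb_i,\qquad c_i=g_ic,\qquad x=g_Mv,
\]
where $g_0=1$.
Then $\{c_{i-1},c_i\}$ is the translate of $\{c,b_ic\}$ by $g_{i-1}v$.
Moreover $|c_{i-1}-c_i|=2\rho+O(1)$, while $|o-c_0|$ and $|c_M-xo|$ are $\rho+O(1)$.
This gives the first condition and the bound on $|xo-o|$.

Consider the broken geodesic through $o,c_0,\dots,c_M,xo$.
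After translating $c_i$ to $c$ by $g_i^{-1}$, the preceding point becomes $o$ or $b_i^{-1}c$, and the following one becomes $vb_{i+1}c$ or $vo$.
Since $\gro o{b_i^{\pm1}c}c\geq\rho-O(1)$ and $\gro o{vo}c=O(1)$, the Gromov product at each break point is $O(1)$.
Hence the broken geodesic follows $[o,xo]$ within $O(1)$.
Each of its points is within $\rho+O(1)$ of some $c_i$, and therefore at distance at least $\rho-O(1)$ from every other apex.
This gives the second condition.

Finally, suppose that $[o,xo]$ overlaps its translate by $\gamma$ by more than $10\rho$.
Then two consecutive apices $c_{i-1},c_i$ are within $O(1)$ of the translate.
They must be two consecutive terms of the sequence $\gamma c_0,\dots,\gamma c_M$.
By the first condition $\gamma$ preserves $\{c_{i-1},c_i\}$, so $\gamma=1$.
Hence $x$ is aperiodic.
\end{proof}

\section{Connections}\label{sec:conn}

\subsection{Holonomy}

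Let $E$ be a group of exponent $n$ that contains $Q$, with a retraction $\pi\colon E\to Q$.

\begin{defi}
An \emph{$E$-connection at level $j$} consists of the following data.
\begin{enumerate}
\item For each $x\in V_j$, a \emph{fiber} $P_x$ with a free and transitive right action of $E$.
\item An action of $\Gamma_j$ on $P=\bigsqcup_xP_x$ that commutes with $E$ and satisfies $gP_x=P_{gx}$.
\item For all $x,y\in V_j$, an $E$-equivariant \emph{transport} $\nabla_{x,y}\colon P_y\to P_x$, such that
\[
\nabla_{x,x}=\mathrm{id},\qquad\nabla_{y,x}=\nabla_{x,y}^{-1},\qquad\nabla_{gx,gy}(gp)=g\nabla_{x,y}(p).
\]
\item A map $\omega\colon P\to Q$ that is invariant under the transports and satisfies $\omega(gpe)=g\,\omega(p)\,\pi(e)$.
\item A point $p_0$ in the fiber of the group vertex $1$, with $\omega(p_0)=1$.
\end{enumerate}
The connection is \emph{flat} on a triangle $\{x,y,z\}$ if $\nabla_{x,y}\nabla_{y,z}=\nabla_{x,z}$.
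Its \emph{holonomy} is the map $h\colon\Gamma_j\to E$ defined by
\[
\nabla_{1,g}(gp_0)=p_0\,h(g).
\]
\end{defi}

The definition gives $h(1)=1$, $h(g^{-1})=h(g)^{-1}$ and $\pi(h(g))=g$ in $Q$.
If the connection is flat on $\{1,g,gg'\}$, then $h(gg')=h(g)h(g')$.
This identity is automatic when two of the three vertices coincide, and we tacitly discard such triples.

\begin{exam}
The \emph{trivial connection} has $E=Q$ and $P=V_j\times Q$, with the diagonal action of $\Gamma_j$.
The transports preserve the second coordinate, and $\omega$ is that coordinate.
It is flat on every triangle, and its holonomy is the projection $\Gamma_j\to Q$.
\end{exam}

We write $E[t]=E*^n\langle t\mid t^n\rangle$, and extend $\pi$ to this group by $\pi(t)=1$.

\subsection{The induction step}

\begin{prop}\label{prop:step}
Let $\T$ be a finite set of triangles of $V_{j+1}$, and put
\[
T'=|\T|+\left\lfloor C|\T|/\rho\right\rfloor .
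\]
There is a set $\T'$ of at most $T'$ triangles of $V_j$ with the following property.
Suppose given an $E$-connection at level $j$ that is flat on $\T'$, with holonomy $h_j$.
\begin{enumerate}
\item
There is an $E$-connection at level $j+1$ that is flat on $\T$, and whose holonomy satisfies $h_{j+1}(g)=h_j(g)$ for every aperiodic $g\in\Gamma_j$.
\item
Let $x\in\Gamma_{j+1}$ be a marker of size $M>3T'$.
There is an $E[t]$-connection at level $j+1$ with the same two properties, such that $h_{j+1}(x)=ete'$ for some $e,e'\in E$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose $r$ by Lemma~\ref{lem:radius}.
For each apex $c$ of $\dot X_j$, we choose a generator $u_c$ of its stabilizer, in such a way that $u_{gc}=gu_cg^{-1}$.
This is possible because the stabilizers are abelian.
We identify $c$ with the ideal vertex $u_c$.
The lifts of Section~\ref{sec:lift} are now all elements of $V_j$.

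By Lemma~\ref{lem:clear}, each essential loop of a triangle of $\T$ has a lift.
If the loop has $l$ terms, we regard this lift as a polygon and divide it into $l-2$ triangles.
Let $\T'$ be the set of all the triangles so obtained.
By \eqref{eq:count}, it has at most $T'$ elements, and the essential loops contain at most $3T'$ segments in all.

\emph{Step 1: fibers and segments.}
Let $v$ be a term of some segment of $X_{j+1}$.
This includes all the vertices that are not buried.
Define $\bar P_v$ as the quotient by $K_j$ of the union of the fibers $P_{\tilde v}$, where $\tilde v$ runs over the lifts of $v$.

We claim that each map $P_{\tilde v}\to\bar P_v$ is bijective.
By Lemma~\ref{lem:lifts}, it suffices to check that $u^n$ acts trivially on $P_u$, for $u=u_c$.
Now $u$ fixes the vertex $u$, so it acts on $P_u$ by an $E$-equivariant bijection.
These bijections form a group isomorphic to $E$, which has exponent $n$.
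This proves the claim.

The fibers $\bar P_v$ inherit commuting actions of $\Gamma_{j+1}$ and $E$, together with the map $\omega$ and the point $p_0$.
For a segment $(v,w)$, choose a lift $(\tilde v,\tilde w)$, and let $\bar\nabla_{v,w}\colon\bar P_w\to\bar P_v$ be the map induced by $\nabla_{\tilde v,\tilde w}$.
The lifts of the segment form one $K_j$-orbit, so this map is well defined.
These transports are equivariant and preserve $\omega$.
Since $\nabla$ is flat on $\T'$, their composite around any loop of a triangle of $\T$ is the identity.

\emph{Step 2: extension to all pairs.}
Let $s$ be a buried vertex.
Any two chains issued from $s$ agree near $s$.
Consider the families $(p_c)$, with $p_c\in\bar P_c$, that are indexed by the terms of such a chain near $s$ and are compatible with the transports along its segments.
We let $\bar P_s$ be the set of their germs at $s$.
The group $E$ acts freely and transitively on it.
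The action of $\Gamma_{j+1}$ and the map $\omega$ extend to these new fibers.

We define the transport between two vertices as the composite of the transports along their chain.
At a buried end, we begin by evaluating the germ at a term close enough to that end.
This gives an $E$-connection at level $j+1$.

Let $\{x,y,z\}\in\T$, with the notation of Section~\ref{sec:loops}.
The loops between consecutive terms of $A_x$ show that the transport from $x$ to $x'$ is the same along the two chains issued from $x$.
The same holds at $y$ and $z$.
Either $x'=y'=z'$, or the composite around the central loop is the identity.
Hence the connection is flat on $\{x,y,z\}$.

If $g\in\Gamma_j$ is non-trivial and aperiodic, then by Lemma~\ref{lem:aper} the chain of $(1,\bar g)$ is a single segment, which has $(1,g)$ as a lift.
So the holonomy of $g$ is unchanged.
This proves the first assertion.

\emph{Step 3: insertion of $t$.}
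Now let $x$ be a marker of size $M>3T'$.
One of its segments $\{c,c'\}=\{c_{i-1},c_i\}$ has no translate in any essential loop of a triangle of $\T$.
We modify the outcome of Step~1 as follows.

Replace each fiber $\bar P_v$ by $\bar P_v\times_EE[t]$, and extend the transports and $\omega$ equivariantly.
Choose $p'$ in the original fiber $\bar P_{c'}$, and let $p=\bar\nabla_{c,c'}(p')$.
Redefine the transports along the translates of this segment by
\[
\bar\nabla_{gc,gc'}(gp'a)=gp\,ta\qquad\text{for }g\in\Gamma_{j+1},\ a\in E[t],
\]
and by the inverse maps in the other direction.
This is consistent, since $\{c,c'\}$ has trivial stabilizer.
It preserves $\omega$, since $\pi(t)=1$.

The essential loops of the triangles of $\T$ are unaffected, and so are the segments joining two group vertices.
Step~2 therefore applies as before.
Exactly one segment of the chain of $(1,x)$ has been modified, and the transports along the others preserve the original fibers.
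Hence the holonomy of $x$ is $ete'$ with $e,e'\in E$.
\end{proof}

\begin{rema}
We always have $T'\leq2|\T|$, and $T'=|\T|$ as soon as $C|\T|<\rho$.
This last inequality is the only place where the exponent depends on the formula.
\end{rema}

\section{Applications}\label{sec:appl}

\subsection{Retractions with partial sections}\label{sec:sections}

\begin{prop}\label{prop:one}
If $CT<\rho$, then the conclusion of Theorem~\ref{thm:sections} holds for $k=1$.
\end{prop}

\begin{proof}
Write $t=t_1$, so that $E_1=Q[t]$.
Choose a finite set $A\subset\Gamma$, and represent each $w\in W$ by a word $\hat w$ in the letters $A\cup\{t\}$.
No inverses are needed, since $t^{-1}=t^{n-1}$.
Let $L\geq1$ bound the total length of these words.

Given $M$, let $d$ be the least integer with $4^d\geq(M+1)L$.
Then $2^d\leq2\sqrt{(M+1)L}$, so we can fix $M$ such that
\begin{equation}\label{eq:M}
M>6\cdot2^d(T+L).
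\end{equation}
By Proposition~\ref{prop:marker}, there is a marker $x\in\Gamma_{j_0}$ of size $M$, with $j_0$ so large that the elements of $A$ move $o$ by at most $1$ in $X_{j_0-1}$.
We define $f\colon E_1\to Q$ as the retraction sending $t$ to $x$.

Let $\hat w(x)\in\Gamma_{j_0}$ be obtained by substituting $x$ for $t$.
It moves $o$ by at most $3\rho(M+1)L$.
Put $j_1=j_0+d$.
As $\epsilon\leq1/4$, the element $\hat w(x)$ moves $o$ by at most $3\rho$ in $X_{j_1}$.
So it is aperiodic at level $j_1$.

Suppose now that the pairs $(g_i,g_i')$ are given.
Since $Q$ is the direct limit of the groups $\Gamma_j$, there are a level $J\geq j_1$ and a set-theoretic section $\iota\colon Q\to\Gamma_J$ such that
\[
\iota(g_ig_i')=\iota(g_i)\iota(g_i')\quad\text{and}\quad\iota(f(w))=\hat w(x)
\]
for every $i$ and every $w\in W$.
Let $\T_J$ consist of the triangles $\{1,\iota(g_i),\iota(g_ig_i')\}$.

\emph{Going down.}
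Proposition~\ref{prop:step} produces successively sets of triangles $\T_{J-1},\T_{J-2},\dots$
Since $CT<\rho$, they have at most $T$ elements, down to level $j_1$.
At that level we add the triangles $\{1,p,p'\}$, where $p$ and $p'$ are the values of two consecutive prefixes of one of the words $\hat w(x)$.
There are at most $L$ of them.
We then continue down to level $j_0-1$.
The number of triangles at most doubles at each step, so $|\T_{j_0}|\leq2^d(T+L)$.

\emph{Going up.}
We start from the trivial connection at level $j_0-1$.
By \eqref{eq:M}, the second assertion of Proposition~\ref{prop:step} applies to $x$.
It gives an $E_1$-connection at level $j_0$, with $h_{j_0}(x)=ete'$ for some $e,e'\in Q$.
The first assertion then gives $E_1$-connections at all levels up to $J$.
The one at level $j$ is flat on $\T_j$.

Let $\alpha$ be the automorphism of $E_1$ that fixes $Q$ and sends $t$ to $ete'$.
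By Lemma~\ref{lem:aper}, $x$ and the elements of $A$ remain aperiodic, so their holonomies do not change.
Thus $h_{j_1}(x)=\alpha(t)$ and $h_{j_1}(a)=a$ for $a\in A$.
Flatness on the added triangles gives $h_{j_1}(\hat w(x))=\alpha(w)$.
As $\hat w(x)$ is aperiodic from level $j_1$ on, we also have $h_J(\hat w(x))=\alpha(w)$.

We set $s=\alpha^{-1}\circ h_J\circ\iota$.
Then $s(f(w))=w$ for every $w\in W$.
Flatness on $\T_J$ gives $s(g_ig_i')=s(g_i)s(g_i')$.
Finally, $\pi(\alpha(t))=\pi(h_{j_0}(x))=x$, so that $f=\pi\circ\alpha$.
Hence $f\circ s=\pi\circ h_J\circ\iota$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
The group $E_k$ is the largest quotient of exponent $n$ of $\Gamma*F_k$.
All the groups $\Gamma*F_k$ embed in $\Lambda=\Gamma*\Gamma$.
So there is $N$, depending only on $\Gamma$ and $T$, such that Proposition~\ref{prop:one} applies to all of them for every odd $n\geq N$.

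We argue by induction on $k$, the case $k=0$ being trivial.
The proposition gives a retraction $f'\colon E_k\to E_{k-1}$ suited to $W$.
The induction hypothesis gives a retraction $f''\colon E_{k-1}\to Q$ suited to $f'(W)$.
Put $f=f''\circ f'$.
Given $T$ pairs in $Q$, take a section $s''$ of $f''$ for these pairs, and then a section $s'$ of $f'$ for their images under $s''$.
The map $s'\circ s''$ has the three required properties.
\end{proof}

\subsection{Formulas with inequations}\label{sec:AE}

\begin{proof}[Proof of Theorem~\ref{thm:AE}]
Let $N$ be given by Theorem~\ref{thm:sections} for $T=3\ell$.
Adding witnesses for $u$ to the parameters, we may assume that $\varphi(z)=\forall x\,\exists y\ \theta(z,x,y)$.
We write each atomic formula of $\theta$ in the form $v=1$, where $v$ is a word.

Let $\xi$ be a tuple in $Q*^nB$.
It lies in a subgroup $E_k$ with $k$ finite.
We look for a tuple $\eta$ in $E_k$ such that $\theta(a,\xi,\eta)$ holds.
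Let $W$ consist of $1$ and of the values at $(a,\xi)$ of all the subwords of $\theta$ that do not involve $y$.
Let $f$ be the retraction given by Theorem~\ref{thm:sections}.
By assumption, there is a tuple $b$ in $Q$ such that $\theta(a,f(\xi),b)$ holds.

A word with $m$ occurrences of $y$ is a product of at most $2m+1$ factors.
Each factor is either a letter $y_i^{\pm1}$ or a subword that does not involve $y$.
Given the values of these factors at $(a,f(\xi),b)$, evaluating all the words of $\theta$ takes at most $2\ell$ multiplications.
We choose a section $s$ that respects these multiplications, as well as the products $b_ib_i^{-1}$ for the at most $\ell$ variables $y_i$ that occur.
Then, for every word $v$ of $\theta$,
\[
s\big(v(a,f(\xi),b)\big)=v(a,\xi,s(b)).
\]
The map $s$ is injective and $s(1)=1$.
So each atomic formula has the same truth value at $(a,f(\xi),b)$ and at $(a,\xi,s(b))$.
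We can therefore take $\eta=s(b)$.
\end{proof}

\subsection{Formal solutions}\label{sec:pos}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Write each atomic formula of $\theta$ as $v=1$.
Let $T$ be the total length of these words, and assume that $CT<\rho$.
We lift $a$ to a tuple in $\Gamma$.

We choose by induction levels $j_1<\dots<j_k$, markers $\xi_i\in\Gamma_{j_i}$, and elements $b_i\in\Gamma$.
At step $i$, Proposition~\ref{prop:marker} gives a marker $\xi_i$ of size $3T+1$.
We take its level $j_i$ so large that $b_1,\dots,b_{i-1}$ and the entries of $a$ move $o$ by at most $1$ in $X_{j_i-1}$.
Since $\varphi(a)$ holds in $Q$, the value $\xi_i$ for $x_i$ can be answered by a value for $y_i$.
We let $b_i$ be a lift of this answer.
In the end, $\theta(a,\xi_1,b_1,\dots,\xi_k,b_k)$ holds in $Q$.

Take $J\geq j_k$ such that all the equations of $\theta$ that this tuple satisfies in $Q$ already hold in $\Gamma_J$.
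Let $\T_J$ consist of the triangles $\{1,p,p'\}$, where $p$ and $p'$ are the values of two consecutive prefixes of a word of $\theta$.
Proposition~\ref{prop:step} gives sets $\T_j$ down to level $j_1-1$, each with at most $T$ triangles.

We start from the trivial connection at level $j_1-1$ and go up.
To reach level $j_i$ we use the second assertion of the proposition, with the marker $\xi_i$ and the letter $t_i$.
At all the other levels we use the first assertion.
Thus, from level $j_i$ to level $j_{i+1}-1$, the connection takes its values in $E_i$.

Let $h$ be the holonomy at level $J$.
The holonomy of an element no longer changes once that element is aperiodic.
Therefore
\[
h(a)=a,\qquad h(\xi_i)=e_it_ie_i'\ \text{ with }e_i,e_i'\in E_{i-1},\qquad h(b_i)\in E_i .
\]
The endomorphism $\alpha$ of $E_k$ that fixes $Q$ and sends $t_i$ to $e_it_ie_i'$ restricts to an automorphism of each $E_i$, by induction on $i$.
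Put $w_i=\alpha^{-1}(h(b_i))$, which is an element of $E_i$.

Let $v=1$ be an equation of $\theta$ that holds at $(a,\xi_1,b_1,\dots,\xi_k,b_k)$.
By flatness on $\T_J$, it also holds at the image of this tuple under $h$.
Applying $\alpha^{-1}$, we see that it holds at $(a,t_1,w_1,\dots,t_k,w_k)$.
Since $\theta$ is positive, this last tuple satisfies $\theta$.

Finally, assume that $\varphi$ is a sentence.
Killing $Q$ turns each $w_i$ into a word in $t_1,\dots,t_i$, and $\theta$ remains true in $\B_k(n)$.
Evaluating these words provides witnesses for $\varphi$ in any group of exponent $n$.
\end{proof}

\end{document}
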